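# Beating Randomized Response Requires Oblivious Transfer: Characterization of Multi-Party Differentially Private Computation

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider $n$ parties, each holding one bit, that run a PPT protocol which is $\epsilon$-differentially private against any $n-1$ of them. If privacy must hold against unbounded observers, no protocol is more accurate than randomized response, and counting the ones incurs error $\Omega(\sqrt n)$. If it must only hold against efficient observers, oblivious transfer (OT) reduces the error to $O(1/\epsilon)$. It has been open whether a weaker assumption suffices for such a gain.

We show that for all constants $n$ and $\epsilon$, and for every task with one-bit inputs, any constant gain over randomized response implies infinitely-often OT. In particular, this holds for counting with mean squared error below $ne^\epsilon/(1+e^\epsilon)^2$, which is exactly what randomized response attains on uniform inputs. For constant-round protocols and inputs of any constant length, every constant gain over information-theoretic protocols has the same implication.

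Our starting point is the observation of Haitner, Mazor, Shaltiel and Silbak [TCC '19] that agreement can be amplified to OT once it is larger than the *square* of the leakage. We use it to show that without OT, the views in any efficient protocol behave as if they were independent given their common part.

## 1 Introduction

Counting is the most basic task of differential privacy [DMNS06]: each of $n$ individuals holds a bit, and the sum should be estimated while every bit stays private. A trusted curator achieves error $O(1/\epsilon)$. Parties that trust nobody can use *randomized response* [War65], where each publishes a noisy copy of its bit. The error is then $\Theta(\sqrt n)$ for constant $\epsilon$, and this loss is unavoidable against unbounded coalitions [BNO08, CSS12]. Given oblivious transfer (OT), however, the parties can emulate the curator by secure computation [GMW87, DKMMN06], and obtain its accuracy with *computational* privacy [BNO08, MPRV09].

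Is OT needed for this? Vadhan [Vad17, Section 10] asks for the minimal assumption under which computationally private protocols outperform information-theoretic ones, and whether an asymptotic gain in a natural statistical task requires OT. To our knowledge, the existing answers concern particular two-party functions. In this paper we give an answer for counting, and for every other task in which each party holds one bit.

### 1.1 Our Results

The number of parties $n\ge2$ and the privacy parameter $\epsilon>0$ are constants, independent of the security parameter $\kappa$. A protocol family with error $o(\sqrt n)$ is covered by fixing a large $n$. We write $q=e^\epsilon/(1+e^\epsilon)$. An *infinitely-often OT* (io-OT) is an efficient protocol that is a semi-honest OT for infinitely many $\kappa$.

#### 1.1.1 Protocols with One-Bit Inputs

The parties may use private channels and any polynomial number of rounds. Privacy is only required against semi-honest coalitions.

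**Definition 1.1** (Differential privacy, informal). A protocol is *$\epsilon$-DP* if flipping an input bit of one party changes the acceptance probability of any efficient test, applied to the joint view of all other parties, by at most a factor of $e^\epsilon$ and an additive $o(1)$.

In a *randomized response protocol*, each party publishes a bit that equals its input with probability $q$. Each party then computes its output from the published bits, public coins and its own input. Kairouz, Oh and Viswanath [KOV15] proved that these protocols are optimal against unbounded observers. We prove that they remain optimal against efficient observers, unless io-OT exists.

**Theorem 1.2** (Beating randomized response implies OT, informal). *Let $\Pi$ be an $\epsilon$-DP PPT protocol with one-bit inputs and finitely many possible outputs. If the input-output behavior of $\Pi$ stays at constant distance from that of every randomized response protocol, then io-OT exists.*

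The theorem is restated as Theorem 6.1. It is tight for every measure of accuracy, since randomized response needs no assumption.

#### 1.1.2 Application: Counting

**Corollary 1.3** (Private counting implies OT, informal). *An $\epsilon$-DP PPT protocol whose common output estimates $\sum_i x_i$ on uniform inputs, with mean squared error below $nq(1-q)$ by a constant, implies io-OT. In particular, so does counting with error $o(\sqrt n)$.*

Randomized response attains $nq(1-q)$ by outputting the posterior mean of the sum.

**Smaller coalitions.** Suppose privacy is only required against $t$ parties, and let $m=\lfloor n/(n-t)\rfloor\ge 2$. We show that worst-case mean squared error below $mq(1-q)$ implies io-OT. For constant $\epsilon$ this is tight up to a constant factor: over private channels, mean squared error $O(m)$ is achievable without assumptions, by summing shares of the noise [DKMMN06, GX17].

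**Parity.** Theorem 1.2 also gives the exact threshold for $n$-party XOR. Computing it with probability above $\frac12+\frac12(2q-1)^n$ implies io-OT.

#### 1.1.3 Extension to Longer Inputs

For longer inputs we compare with all information-theoretic protocols, and require a constant number of rounds.

**Theorem 1.4** (Constant-round protocols, informal). *Let $\Pi$ be a constant-round $\epsilon$-DP PPT protocol with inputs and outputs of constant length. If its behavior stays at constant distance from that of every protocol that is $\epsilon$-DP against unbounded observers, then io-OT exists.*

**Perspective.** Our conclusions have three limitations. The OT is secure only infinitely often, and only against uniform adversaries. The reduction is not black-box, since the OT protocol runs algorithms whose existence we prove but which we do not exhibit. Finally, if $n$ grows with $\kappa$, we handle counting with constant error, but not with error $n^{0.49}$. Similar limitations appear in the key-agreement dichotomy of [HNOSS18].

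### 1.2 Related Work

**Minimal assumptions for differentially private computation.** Information-theoretic lower bounds were proved for counting [BNO08, CSS12], for two-party inner product [MMPRTV10], and for Boolean functions [GMPS13, KOV15]. For two-party XOR, optimal accuracy implies OT [GKMPS16], and advantage $c\epsilon^2$ implies infinitely-often key agreement [HNOSS18]. For two-party inner product, non-trivial accuracy implies key agreement [HMST22], and sufficiently small error implies OT [HMSTY25].

The closest work is that of Haitner, Mazor, Shaltiel and Silbak [HMSS19]. They show that two-party XOR with advantage $c\epsilon^2$, for a large constant $c$, implies OT. They obtain standard OT and allow vanishing parameters, so our result does not subsume theirs. Ours has the exact threshold, and applies to any number of parties and to every task.

**Amplification of weak OT.** Our amplification follows [HMSS19], whose protocol is a form of Maurer's advantage distillation [Mau93]. We combine it with the good-set/bad-set idea of Crépeau and Kilian [CK88], and with Wullschleger's computational amplification theorem [Wul07].

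**Dichotomy theorems.** Haitner, Nissim, Omri, Shaltiel and Silbak [HNOSS18] showed that a protocol either yields infinitely-often key agreement, or has outputs that look independent given the transcript. Theorem 5.2 is an analogue for OT. Like them, we use near-optimal efficient predictors on a subsequence of security parameters; see also the leakage simulation lemma [TTV09, JP14]. Our way of passing to a limit imitates Furstenberg's correspondence principle [Fur77]. The completeness of non-trivial finite correlations is classical [Kil00]. Lindell, Omri and Zarosim [LOZ12] derived io-OT from constant-round secure computation of certain incomplete functions.

### Paper Organization

Section 2 sketches the proof, and Section 3 contains definitions and the amplification theorem that we cite. Section 4 constructs OT from protocols with small mean-square leakage. Section 5 proves the dichotomy, and Section 6 applies it to differential privacy.

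## 2 Our Technique

### 2.1 Correlation versus Squared Leakage

Suppose two parties output $\pm1$ bits with correlation $\alpha$, and each can predict the other's bit with root-mean-square advantage at most $\lambda$. The idea of [HMSS19] is to take $\ell=\Theta(1/\alpha)$ executions and keep them only if the outputs agree in all of them or in none. This raises the agreement to a constant. Leakage accumulates like relative entropy, so it only reaches $O(\lambda\sqrt\ell)$. Hence $\alpha\gg\lambda^2$ gives OT.

To get exact thresholds we need the constant in this condition to be one. Multiplying the outputs of $k$ executions changes the ratio $\alpha/\lambda^2$ to $(\alpha/\lambda^2)^k$, so $\alpha>\lambda^2$ is enough.

### 2.2 Finding the Right Outputs

For XOR, privacy directly bounds the leakage of both parties. For counting it does not. A protocol may add extra noise that everybody can remove by a heavy, yet polynomial, computation. This noise inflates the leakage without affecting privacy. The outputs to which we should apply the amplification therefore depend on which efficient predictors exist.

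We handle all predictors at once. List every efficient test on each party's view, and pass to a subsequence of $\kappa$ along which the joint distribution of the results converges. In the limit, the best efficient prediction by a party is a conditional expectation. Let $P$ and $Q$ be these operators for the two parties.

If $P$ and $Q$ do not commute, then $PQP$ has a spectral value $\tau\in(0,1)$. An approximate eigenvector gives outputs with correlation $\tau$ and leakages $\sqrt\tau$ and $\tau$. Since $\tau>\tau^{3/2}$, rescaling gives $\alpha>\lambda^2$, and hence OT. If they do commute, the two views are independent given the information that both parties have.

### 2.3 From Two Parties to Many

Assume that io-OT does not exist, and apply the above to each party $i$ against the coalition of all the others. Let $\mathcal W$ collect the $n$ pieces of common information. Every coalition of $n-1$ parties knows $\mathcal W$, so $\mathcal W$ is differentially private. Given $\mathcal W$, all $n$ views are independent. These are the two properties of an information-theoretic transcript that make randomized response optimal.

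## 3 Preliminaries

### 3.1 Notation

PPT algorithms are uniform, run in strict polynomial time, and receive $1^\kappa$ as an implicit input. The letter $I$ denotes an infinite subset of $\mathbb N$. Statistical distance is denoted by $\mathrm{SD}$, and $\|\cdot\|$ is the $L^2$ norm. For $i\in[n]$ we write $-i$ for $[n]\setminus\{i\}$.

### 3.2 Distributions

The next fact is the mean-square form of the repetition bound of [HMSS19]. Its proof is in Appendix A.

**Fact 3.1.** *Let $(V,S)$ be jointly distributed with $S\in\{\pm1\}$ and $\|\mathrm E[S\mid V]\|\le\lambda\le\frac12$. Let $D$ be the distribution of $V$, and $D_s$ its distribution given $S=s$. Then for every $s_1,\dots,s_m\in\{\pm1\}$,*
$$\mathrm{SD}(D_{s_1}\times\dots\times D_{s_m},\,D^m)\le\lambda\sqrt{2m}.$$

Two ensembles are *$\eta$-indistinguishable on $I$* if every PPT distinguisher has advantage at most $\eta+o(1)$ as $\kappa\to\infty$ in $I$. If both are PPT samplable and $m$ is a constant, a hybrid argument shows that their $m$-fold products are $m\eta$-indistinguishable on $I$.

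### 3.3 Protocols and Differential Privacy

A party's view consists of its input, its entire random tape and the messages it received. The view determines the party's output. We consider $n$-party protocols with inputs in $\{0,1\}^d$ and outputs in a finite set $\mathcal O$, where $n$, $d$ and $\mathcal O$ do not depend on $\kappa$. Let $V_S(x)$ be the joint view of the parties in $S$ on input $x=(x_1,\dots,x_n)$.

**Definition 3.2** (Differential privacy). A PPT protocol is *$\epsilon$-DP against $t$ parties on $I$* if the following holds for every $S$ with $|S|\le t$, every $x,x'$ that differ in one bit held outside $S$, and every PPT $\mathsf D$:
$$\Pr[\mathsf D(V_S(x))=1]\le e^\epsilon\Pr[\mathsf D(V_S(x'))=1]+o(1)\qquad(\kappa\to\infty,\ \kappa\in I).$$
When $t$ is omitted, $t=n-1$.

The *behavior* of a protocol is the finite table $B_\kappa(x,o)=\Pr[\text{the outputs on input }x\text{ are }o]$, for $o\in\mathcal O^n$.

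**Definition 3.3** (Randomized response). Let $d=1$. A *randomized response protocol* is specified by distributions $\{R_y\}_{y\in\{0,1\}^n}$ over tuples $\phi=(\phi_1,\dots,\phi_n)$ of functions $\phi_i:\{0,1\}\to\mathcal O$. Party $i$ broadcasts a bit $y_i$ that equals $x_i$ with probability $q$. One party then samples $\phi\gets R_y$ and broadcasts it, and party $i$ outputs $\phi_i(x_i)$. The set of behaviors of these protocols is denoted by $\mathrm{RR}_\epsilon$.

These protocols are $\epsilon$-DP against unbounded observers. The set $\mathrm{RR}_\epsilon$ is a linear image of a product of simplices, and is therefore compact.

### 3.4 Oblivious Transfer

An *OT on $I$* is a PPT protocol that computes $((\sigma_0,\sigma_1),c)\mapsto(\bot,\sigma_c)$ with the standard semi-honest security against PPT distinguishers, when $\kappa$ is restricted to $I$. We say that *io-OT exists* if there is an OT on some $I$.

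**Definition 3.4** (Weak OT [Wul07]). Consider a no-input PPT protocol in which $\mathsf A$ outputs bits $(\sigma_0,\sigma_1)$ and $\mathsf B$ outputs bits $(c,\sigma)$. Let $E$ be the indicator of $\sigma\ne\sigma_c$. The protocol is a *$\theta$-weak OT on $I$* if for every PPT $\mathsf D$ and all large $\kappa\in I$,
$$\Pr[E=1]\le\theta,\qquad \Pr[\mathsf D(V^{\mathsf A},E)=c]\le\tfrac{1+\theta}2,\qquad \Pr[\mathsf D(V^{\mathsf B},E)=\sigma_{1-c}]\le\tfrac{1+\theta}2 .$$

**Theorem 3.5** ([Wul07]). *There is a constant $\theta_0\in(0,\frac12)$ such that a $\theta_0$-weak OT on $I$ implies an OT on $I$.*

Wullschleger states this for $I=\mathbb N$. His reduction turns an attack on security parameter $\kappa$ into a predictor for the same $\kappa$, so it applies to any $I$.

### 3.5 Commuting $\sigma$-Algebras

All $\sigma$-algebras are taken to contain the null sets. Conditional expectation given $\mathcal F$ is the orthogonal projection onto $L^2(\mathcal F)$. Two $\sigma$-algebras $\mathcal F$ and $\mathcal G$ *commute* if their projections do. In that case, for every $f\in L^2(\mathcal F)$, the variable $\mathrm E[f\mid\mathcal G]$ is measurable with respect to $\mathcal F\cap\mathcal G$.

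## 4 Amplification of Protocols with Small Mean-Square Leakage

We need a variant of the amplification theorem of [HMSS19]. The leakage is bounded on average rather than pointwise, and the simulation error is a small constant rather than negligible.

**Definition 4.1** (Correlation and leakage). Let $\Pi=(\mathsf A,\mathsf B)$ be a no-input PPT protocol with outputs $O^{\mathsf A},O^{\mathsf B}\in\{\pm1\}$.

- $\Pi$ has *correlation $\alpha$ on $I$* if $\alpha\le\mathrm E[O^{\mathsf A}O^{\mathsf B}]\le\frac12$ for all large $\kappa\in I$.
- $\Pi$ has *leakage $\lambda$ on $I$* if for each party $\mathsf P$, with peer $\mathsf P'$, and each $\eta>0$, there is a PPT $\mathsf{Sim}$ with output in $\{\pm1\}$ such that:
  1. $(V^{\mathsf P},O^{\mathsf P'})$ and $(V^{\mathsf P},\mathsf{Sim}(V^{\mathsf P}))$ are $\eta$-indistinguishable on $I$;
  2. $\|\mathrm E[\mathsf{Sim}(V^{\mathsf P})\mid V^{\mathsf P}]\|\le\lambda$ for all large $\kappa\in I$.

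**Theorem 4.2** (Small leakage implies OT). *If a protocol has correlation $\alpha$ and leakage $\lambda$ on $I$, for constants with $\alpha>\lambda^2$, then there is an OT on $I$.*

The proof has two steps, carried out in Sections 4.1 and 4.2.

**Lemma 4.3** (Gap amplification). *Let $\Pi$ have correlation $\alpha>0$ and leakage $\lambda$ on $I$. Let $\Pi^k$ run $\Pi$ independently $k$ times, with each party outputting the product of its outputs. Then $\Pi^k$ has correlation $\alpha^k$ and leakage $\lambda^k$ on $I$.*

**Lemma 4.4** (Large gap to weak OT). *For every $\theta\in(0,\frac12)$ there is a $K$ such that a protocol with correlation $\alpha>0$ and leakage $\lambda$ on $I$, where $\alpha\ge K\lambda^2$, yields a $\theta$-weak OT on $I$.*

*Proof of Theorem 4.2.* Let $K$ be the constant of Lemma 4.4 for $\theta_0$, and choose $k$ with $\alpha^k\ge K\lambda^{2k}$. Apply Lemma 4.4 to $\Pi^k$, and then Theorem 3.5. ∎

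### 4.1 Gap Amplification

*Proof of Lemma 4.3.* The correlation of $\Pi^k$ is the $k$-th power of that of $\Pi$. Given $\eta$, take a simulator for $\Pi$ with error $\eta/k$. Apply it independently to the $k$ views and multiply the results. A hybrid argument gives $\eta$-indistinguishability. The conditional mean of the product is a product of $k$ independent conditional means, so its norm is at most $\lambda^k$. ∎

### 4.2 From a Large Gap to Weak OT

Set $L=\frac12\ln(2/\theta)$ and $K=64(L+2)/\theta^2$. Let $\ell$ be the smallest even integer with $\ell\ge L/\alpha$, and choose a constant $N$ with $(1-4^{-2\ell})^N\le\theta/2$. Since $\alpha\le\frac12$, we have $\ell\le(L+2)/\alpha$ and $\lambda\le\frac12$. Moreover,
$$2\lambda\sqrt\ell\le\theta/4. \tag{1}$$

**Protocol 4.5** (Weak OT).

*Parameters:* $\ell$ and $N$.

*Operation:*

1. The parties run $\Pi$ independently $2\ell N$ times. The executions are divided into $N$ *attempts*, each consisting of two *blocks*, numbered $0$ and $1$, of $\ell$ executions.
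2. In each block, let $a_1,\dots,a_\ell$ and $b_1,\dots,b_\ell$ be the outputs of $\mathsf A$ and $\mathsf B$, and let $s_i=a_ib_i$. Party $\mathsf A$ sends $(a_1a_i)_{i\le\ell}$. From this, $\mathsf B$ learns the *pattern* $(s_1,\dots,s_\ell)$ up to sign.
3. A block is *constant* if all its $s_i$ are equal, and *balanced* if exactly half of them are $1$. An attempt is *useful* if it has one block of each kind. Party $\mathsf B$ announces the first useful attempt.
4. In that attempt, $\mathsf A$ outputs as $\sigma_j$ the bit $a_1$ of block $j$. Party $\mathsf B$ outputs the number $c$ of the constant block, and as $\sigma$ the bit $b_1$ of that block.

If no attempt is useful, $\mathsf B$ says so and both parties output fresh uniform bits.

Lemma 4.4 follows from the next two claims.

**Claim 4.6** (Correctness). *$\Pr[E=1]\le\theta$ for all large $\kappa\in I$.*

*Proof.* The $s_i$ are independent, with mean $u\in[\alpha,\frac12]$. Each takes either value with probability at least $\frac14$, so an attempt is useful with probability at least $4^{-2\ell}$. All attempts therefore fail with probability at most $\theta/2$.

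In a useful attempt, $E=1$ exactly when the constant block has pattern $(-1,\dots,-1)$. This has conditional probability at most $\big(\frac{1-u}{1+u}\big)^\ell\le e^{-2\alpha\ell}\le\theta/2$. ∎

**Claim 4.7** (Security). *Protocol 4.5 satisfies both prediction bounds of Definition 3.4.*

*Proof.* Fix a party $\mathsf P$ and a PPT predictor $\mathsf D$. The experiment in which $\mathsf D$ tries to guess its target can be run efficiently from $2\ell N$ independent samples of $(V^{\mathsf P},O^{\mathsf P'})$. Replace these by samples of $(V^{\mathsf P},\mathsf{Sim}(V^{\mathsf P}))$, using a simulator with error $\theta/(16\ell N)$. The success probability changes by at most $\theta/8+o(1)$. It remains to bound it by $\frac12+\theta/4$ in the simulated experiment.

If no attempt is useful, the target is uniform given the predictor's input. Otherwise, condition on the index of the first useful attempt and on all samples outside it. This attempt is then distributed as a single attempt conditioned on being useful, and usefulness depends only on its pattern $s\in\{\pm1\}^{2\ell}$.

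In one simulated execution, the variable $S=O^{\mathsf P}\cdot\mathsf{Sim}(V^{\mathsf P})$ satisfies $\|\mathrm E[S\mid V^{\mathsf P}]\|\le\lambda$. By Fact 3.1 and (1), for every fixed $s$ the $2\ell$ views of $\mathsf P$ are $\theta/4$-close to a distribution that does not depend on $s$. At a cost of $\theta/4$, we may thus take these views to be independent of $s$. We show that $\mathsf D$ then succeeds with probability exactly $\frac12$.

- *Case $\mathsf P=\mathsf A$.* Both $c$ and $E$ are functions of $s$, and the view of $\mathsf A$ is independent of $s$. Exchanging the patterns of the two blocks preserves the distribution of $s$ and the value of $E$, and flips $c$.
- *Case $\mathsf P=\mathsf B$.* The messages $a_1a_i=b_1b_is_1s_i$ depend on each block's pattern only up to sign. Negating the pattern of the balanced block preserves the distribution of $s$, the view of $\mathsf B$ and the value of $E$. It flips $\sigma_{1-c}$, which is the product $b_1s_1$ in that block. ∎

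## 5 A Dichotomy for Two-Party Protocols

A *test* is a PPT algorithm with output in $\{0,1\}$. There are countably many tests. A *test sequence* for a view is a countable list of tests, applied to that view, in which every test appears infinitely often.

**Definition 5.1** (Limit of a protocol). Fix a no-input PPT protocol and test sequences for finitely many of its (joint) views. Let $\mu_\kappa$ be the joint distribution of all test results in one execution, where each entry of each list uses independent coins. A probability measure $\mu$ is a *limit along $I$* if $\mu_\kappa(G)\to\mu(G)$, as $\kappa\to\infty$ in $I$, for every event $G$ that depends on finitely many coordinates.

By diagonalization and Kolmogorov's extension theorem, every infinite set has an infinite subset along which a limit exists.

**Theorem 5.2** (Dichotomy). *Let $\Pi=(\mathsf A,\mathsf B)$ be a no-input PPT protocol, and let $\mu$ be a limit along $I$ for test sequences for $V^{\mathsf A}$ and $V^{\mathsf B}$. Let $\mathcal F_{\mathsf A}$ and $\mathcal F_{\mathsf B}$ be the $\sigma$-algebras generated by the two sequences of coordinates. Then either $\mathcal F_{\mathsf A}$ and $\mathcal F_{\mathsf B}$ commute, or there is an OT on $I$.*

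Let $P$ and $Q$ be the projections onto $L^2(\mathcal F_{\mathsf A})$ and $L^2(\mathcal F_{\mathsf B})$. An *$\mathsf A$-function* is a function of finitely many of $\mathsf A$'s coordinates that takes dyadic rational values. These functions are dense in $L^2(\mathcal F_{\mathsf A})$. Party $\mathsf A$ can evaluate one in polynomial time by running the relevant tests. We define $\mathsf B$-functions in the same way.

**Claim 5.3.** *If $PQ\ne QP$, then there are an $\mathsf A$-function $f$ and a $\mathsf B$-function $g$, with values in $[-\frac12,\frac12]$, such that $\mathrm E_\mu[fg]>\max\{\|Qf\|,\|Pg\|\}^2$.*

**Claim 5.4.** *Let $f$ and $g$ be as in Claim 5.3, and suppose that $\lambda>\max\{\|Qf\|,\|Pg\|\}$ and $\alpha<\mathrm E_\mu[fg]$. Then some protocol has correlation $\alpha$ and leakage $\lambda$ on $I$.*

*Proof of Theorem 5.2.* If $PQ\neq QP$, Claim 5.3 allows us to choose the constants of Claim 5.4 with $\alpha>\lambda^2$. Theorem 4.2 then gives an OT on $I$. ∎

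**Proving Claim 5.3.** The operator $T=PQP$ is self-adjoint, with spectrum in $[0,1]$. A direct expansion gives
$$(QP-PQP)^*(QP-PQP)=T-T^2 .$$
If the spectrum were contained in $\{0,1\}$, we would have $T^2=T$, and so $QP=PQP$. Taking adjoints would give $PQ=QP$. Hence the spectrum contains some $\tau\in(0,1)$, and there are unit vectors $v_j$ with $\|Tv_j-\tau v_j\|\to0$.

Put $f_j=Pv_j$ and $g_j=QPv_j$. Then
$$\mathrm E_\mu[f_jg_j]=\|Qf_j\|^2=\langle v_j,Tv_j\rangle\to\tau,\qquad \|Pg_j\|=\|Tv_j\|\to\tau .$$
As $\tau>\tau^{3/2}$, a large $j$ gives $f\in L^2(\mathcal F_{\mathsf A})$ and $g\in L^2(\mathcal F_{\mathsf B})$ with $\mathrm E_\mu[fg]>\|Qf\|\,\|Pg\|>0$.

Replacing $(f,g)$ by $(cf,g/c)$ for a suitable $c>0$ makes the two norms equal, which gives the inequality of the claim. This inequality is strict and both sides are continuous in $L^2$, so we may take $f$ to be an $\mathsf A$-function and $g$ a $\mathsf B$-function. Finally, dividing both by a large power of two preserves the inequality and brings the values into $[-\frac12,\frac12]$. ∎

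**Proving Claim 5.4.** The parties run $\Pi$. Party $\mathsf A$ evaluates $f$ and outputs a $\pm1$ bit with mean $f$, and $\mathsf B$ does the same with $g$. The correlation is $\mathrm E_{\mu_\kappa}[fg]$, which converges to $\mathrm E_\mu[fg]\in(\alpha,\frac14]$.

We bound the leakage to $\mathsf A$; the other case is symmetric. The new view of $\mathsf A$ is $(V^{\mathsf A},\rho)$, where $\rho$ denotes her additional coins. Given $\eta$, choose an $\mathsf A$-function $h$ with values in $[-1,1]$ such that $\|h-Pg\|\le\eta$ and $\|h\|<\lambda$. The simulator evaluates $h$ on $V^{\mathsf A}$ with fresh coins, and outputs a $\pm1$ bit with mean $h$. By Jensen's inequality, the second moment of its conditional mean is at most $\mathrm E_{\mu_\kappa}[h^2]$. This is below $\lambda^2$ for large $\kappa\in I$.

Let $\mathsf D$ be a PPT distinguisher. For $b\in\{\pm1\}$, let $D_b$ be the test that, given $V^{\mathsf A}$, samples a fresh $\rho$ and runs $\mathsf D((V^{\mathsf A},\rho),b)$. Since every test appears infinitely often, we can identify $D_1$ and $D_{-1}$ with coordinates on which $h$ does not depend. Given the two views in $\Pi$, the coins $\rho$ are independent of both the real and the simulated output of $\mathsf B$. The signed advantage of $\mathsf D$ is therefore
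$$\tfrac12\,\mathrm E_{\mu_\kappa}[(D_1-D_{-1})(g-h)] .$$
As $D_1-D_{-1}$ is $\mathcal F_{\mathsf A}$-measurable, this converges to $\frac12\mathrm E_\mu[(D_1-D_{-1})(Pg-h)]$, whose absolute value is at most $\eta/2$. ∎

## 6 Characterization of Multi-Party Differentially Private Computation

### 6.1 One-Bit Inputs

We now give the formal version of Theorem 1.2.

**Theorem 6.1.** *Let $\Pi$ be a PPT $n$-party protocol with one-bit inputs that is $\epsilon$-DP on $I$. If io-OT does not exist, then the distance between $B_\kappa$ and $\mathrm{RR}_\epsilon$ tends to zero as $\kappa\to\infty$ in $I$.*

The main step holds for any input length $d$. Run $\Pi$ with each party sampling a uniform input $X_i$, and let $O_i$ be its output. For each nonempty $S\subseteq[n]$ fix a test sequence for $V_S$, and let $\mu$ be a limit along an infinite subset of $I$. Let $\mathcal F_S$ be generated by the coordinates of all nonempty $S'\subseteq S$. We use two properties of these $\sigma$-algebras:

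- **(P1)** $\mathcal F_i$ and $\mathcal F_{-i}$ are generated by disjoint sets of coordinates, which form test sequences for $V_i$ and $V_{-i}$.
- **(P2)** $\mathcal F_j\subseteq\mathcal F_{-i}$ whenever $j\ne i$.

Finitely many deterministic tests read $X_i$ and $O_i$ off $V_i$. Both are thus $\mathcal F_i$-measurable variables under $\mu$. The input $X$ is uniform, and $B(x,o)=\mu(O=o\mid X=x)$ is the limit of $B_\kappa$ along the chosen subset.

**Lemma 6.2** (A virtual transcript). *Assume that $\Pi$ is $\epsilon$-DP on $I$, that (P1) and (P2) hold, and that io-OT does not exist. Let $\mathcal W$ be generated by the $n$ intersections $\mathcal F_i\cap\mathcal F_{-i}$, and let $p_i(a)=\mu(X_i=a\mid\mathcal W)$. Then:*

1. *Independence: $\mathcal F_1,\dots,\mathcal F_n$ are independent given $\mathcal W$, and $p_i(a)=\mu(X_i=a\mid\mathcal F_{-i})$.*
2. *Privacy: almost surely, $p_i(a)\le e^\epsilon p_i(a')$ whenever $a$ and $a'$ differ in one bit. In particular, $p_i(a)>0$.*
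3. *Outputs: the space can be extended by random functions $\Phi_i:\{0,1\}^d\to\mathcal O$ such that $\Phi=(\Phi_1,\dots,\Phi_n)$ is independent of $X$ given $\mathcal W$, and $(X,\Phi_1(X_1),\dots,\Phi_n(X_n))$ is distributed as $(X,O)$.*

Given the lemma, the theorem follows by an argument in the spirit of [KOV15].

*Proof of Theorem 6.1.* Suppose the distance is at least some $\gamma>0$ on an infinite subset of $I$, and take the limit $\mu$ inside this subset. We reach a contradiction by showing that $B\in\mathrm{RR}_\epsilon$.

By Item 2, $p_i(1)\in[1-q,q]$. We can therefore write $p_i(1)=w_iq+(1-w_i)(1-q)$, with $w_i\in[0,1]$ measurable with respect to $\mathcal W$. Given $\mathcal W$, draw bits $Y_i$ with $\Pr[Y_i=1]=w_i$, independently of each other and of $\Phi$. Let $Z_1,\dots,Z_n$ be fresh independent bits with $\Pr[Z_i=0]=q$, and put $X'=Y\oplus Z$.

Given $\mathcal W$, the bits $X'_i$ are independent, have distributions $p_i$, and are independent of $\Phi$. By Items 1 and 3, $(X',\Phi)$ is distributed as $(X,\Phi)$. In particular, $X'$ is uniform. For every nonempty $S\subseteq[n]$,
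$$0=\mathrm E\big[(-1)^{\sum_{i\in S}X'_i}\big]=(2q-1)^{|S|}\,\mathrm E\big[(-1)^{\sum_{i\in S}Y_i}\big],$$
so $Y$ is uniform as well. It follows that $X'$ is independent of $Z$. Hence, given $X'=x$, the vector $Y$ is distributed as the randomized response to $x$.

Finally, $Z$ is independent of $(Y,\Phi)$, so $\Phi$ is independent of $X'$ given $Y$. Let $R_y$ be the distribution of $\Phi$ given $Y=y$. By Item 3, the randomized response protocol specified by $\{R_y\}$ has behavior $B$. ∎

**Proving Lemma 6.2.**

*Independence.* Fix $i$, and consider the two-party protocol in which $\mathsf A$ plays party $i$ and $\mathsf B$ plays all the others. Its views are $V_i$ and $V_{-i}$. By (P1) and Theorem 5.2, $\mathcal F_i$ and $\mathcal F_{-i}$ commute.

Every intersection $\mathcal F_j\cap\mathcal F_{-j}$ is contained in $\mathcal F_{-i}$. This is clear for $j=i$, and follows from (P2) otherwise. Thus
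$$\mathcal F_i\cap\mathcal F_{-i}\subseteq\mathcal W\subseteq\mathcal F_{-i}.$$
For a bounded $\mathcal F_i$-measurable $f_i$, the variable $\mathrm E[f_i\mid\mathcal F_{-i}]$ is measurable with respect to $\mathcal F_i\cap\mathcal F_{-i}$. Therefore
$$\mathrm E[f_i\mid\mathcal F_{-i}]=\mathrm E[f_i\mid\mathcal W]. \tag{2}$$
This gives the formula for $p_i$. Now take such an $f_i$ for every $i$. The product $f_2\cdots f_n$ is $\mathcal F_{-1}$-measurable, so conditioning first on $\mathcal F_{-1}$ and using (2) yields
$$\mathrm E[f_1\cdots f_n\mid\mathcal W]=\mathrm E[f_1\mid\mathcal W]\cdot\mathrm E[f_2\cdots f_n\mid\mathcal W].$$
Repeating this for $f_2,\dots,f_{n-1}$ proves independence.

*Privacy.* Let $x$ and $x'$ differ in one bit of party $i$. An event $G\in\mathcal F_{-i}$ that depends on finitely many coordinates is the acceptance event of a PPT algorithm applied to $V_{-i}$. Taking the limit in Definition 3.2 gives
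$$\mu(G\mid X=x)\le e^\epsilon\,\mu(G\mid X=x').$$
Every event in $\mathcal F_{-i}$ is approximated in measure by such events, so the inequality holds for all $G\in\mathcal F_{-i}$. Averaging over the other parties' inputs gives $\mu(G,\,X_i=a)\le e^\epsilon\mu(G,\,X_i=a')$. By Item 1, this means that $p_i(a)\le e^\epsilon p_i(a')$ almost surely. Positivity follows because the hypercube is connected and $\sum_a p_i(a)=1$.

*Outputs.* Using fresh randomness for each $i$ and $a$, let $\Phi_i(a)=o$ with probability $\mu(X_i=a,\,O_i=o\mid\mathcal W)/p_i(a)$. Then $\Phi$ is independent of $X$ given $\mathcal W$. Given $\mathcal W$, the pairs $(X_i,\Phi_i(X_i))$ are independent, and each is distributed as $(X_i,O_i)$. By Item 1, the pairs $(X_i,O_i)$ are also independent given $\mathcal W$. ∎

### 6.2 Counting and Parity

A protocol has a *common output* if all parties always output the same value $O$.

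**Corollary 6.3.** *Let $\Pi$ be a PPT protocol with one-bit inputs and a common output, and let $\gamma>0$. Each of the following conditions, if it holds for all $\kappa\in I$, implies io-OT.*

1. *$\Pi$ is $\epsilon$-DP on $I$, and $\mathrm E[(O-\sum_iX_i)^2]\le nq(1-q)-\gamma$ for uniform $X$.*
2. *$\Pi$ is $\epsilon$-DP against $t$ parties on $I$, where $m=\lfloor n/(n-t)\rfloor\ge2$, and $\mathrm E[(O-\sum_ix_i)^2]\le mq(1-q)-\gamma$ for every input $x$.*
3. *$\Pi$ is $\epsilon$-DP on $I$, and $\Pr[O=\bigoplus_iX_i]\ge\frac12+\frac12(2q-1)^n+\gamma$ for uniform $X$.*

*Proof.* In Item 1, clip the output to $[0,n]$ and round it to a fine constant grid. This makes the output set finite and increases the mean squared error by at most $\gamma/2$.

Assume that io-OT does not exist. By Theorem 6.1 and compactness, some limit point of $B_\kappa$ is the behavior of a randomized response protocol, and this protocol also has a common output. Every $y$ has positive probability under every input. So every $\phi$ in the support of $R_y$ satisfies $\phi_1(a)=\phi_2(b)$ for all $a$ and $b$. The output is thus a randomized function of $y$ alone.

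For uniform $X$, given $y$, the bits $X_i$ are independent and each equals $y_i$ with probability $q$. Their sum has conditional variance $nq(1-q)$, and their parity has conditional bias $(2q-1)^n$. This contradicts Items 1 and 3, respectively.

For Item 2, split the parties into $m$ groups, each of size at least $n-t$. Let a single party play each group, giving its own bit to one member and $0$ to the rest. The complement of a group has at most $t$ members, so the resulting $m$-party protocol is $\epsilon$-DP on $I$. It satisfies Item 1 with $m$ in place of $n$. ∎

The last step does not need $n$ to be constant. Suppose $n=n(\kappa)$ is unbounded and at most polynomial, and privacy against $n-1$ parties holds for every sequence of neighboring inputs. We can then form any constant number $m$ of groups for infinitely many $\kappa$. Hence worst-case mean squared error $O(1)$ implies io-OT in this setting too.

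### 6.3 Extension to Longer Inputs

The formal version of Theorem 1.4 is as follows. The protocol that it provides may send real-valued messages.

**Theorem 6.4.** *Let $\Pi$ be a PPT protocol with inputs in $\{0,1\}^d$ that is $\epsilon$-DP on $I$ and sends a constant number $r$ of messages in a fixed order. If io-OT does not exist, then every limit point of $\{B_\kappa\}_{\kappa\in I}$ is the behavior of an $(r+1)$-message broadcast protocol that is $\epsilon$-DP against unbounded observers.*

*Proof.* Let $s_k$ be the sender of message $k$, and let $V_{S,k}$ be the view of $S$ after $k$ messages. Let $k^S$ be the largest $k'\in\{k,\dots,r\}$ such that $s_{k+1},\dots,s_{k'}\in S$. Since views contain the random tapes, $V_{S,k^S}$ is efficiently computable from $V_{S,k}$.

Fix test sequences for all the views $V_{S,k}$. Take a limit $\mu$ along a set on which $B_\kappa$ converges to the given limit point. Let $\mathcal F_{S,k}$ be generated by the coordinates of all $V_{S',k'}$ with $\emptyset\ne S'\subseteq S$ and $k'\le k^S$. These $\sigma$-algebras increase with $S$ and with $k$.

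For each $k$, they satisfy (P1) and (P2) for the protocol truncated after $k$ messages, which is also $\epsilon$-DP. Lemma 6.2 thus provides $\sigma$-algebras $\mathcal W_0\subseteq\dots\subseteq\mathcal W_r$ and posteriors $p_{i,k}$. Each $p_{i,0}$ is uniform, because $V_{-i,0}$ is independent of $X_i$. If $i\ne s_k$, then $\mathcal F_{-i,k}=\mathcal F_{-i,k-1}$, and so $p_{i,k}=p_{i,k-1}$ by Item 1.

**The messages.** Define $M_k=p_{s_k,k}$. Then $M_{\le k}$ is $\mathcal W_k$-measurable and determines every $p_{i,k}$. By Item 1,
$$\mu(X=x\mid M_{\le k})=\prod_i p_{i,k}(x_i). \tag{3}$$
By Bayes' rule, the distribution of $M_k$ given $M_{<k}$ and $X=x$ has density
$$M_k(x_{s_k})\big/p_{s_k,k-1}(x_{s_k})$$
with respect to its distribution given $M_{<k}$ alone. This density depends on $x$ only through $x_{s_k}$. Party $s_k$ can therefore sample $M_k$ from its own input and the earlier messages, and broadcast it.

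**The outputs.** Let $\Phi$ be given by Item 3 for $\mathcal W_r$. The distribution of $X$ given $\mathcal W_r$ and $\Phi$ is the product in (3) for $k=r$, which is a function of $M_{\le r}$. So $\Phi$ is independent of $X$ given $M_{\le r}$. One party samples $\Phi$ given $M_{\le r}$ and broadcasts it, and party $i$ outputs $\Phi_i(x_i)$. By Item 3, this protocol has the required behavior.

**Privacy.** On input $x$, the transcript has density $2^{nd}\prod_ip_{i,r}(x_i)$ with respect to its distribution on a uniform input. By Item 2, flipping one input bit changes this density by a factor of at most $e^\epsilon$. The view of a coalition can be sampled from the transcript and the coalition's own inputs. ∎

## Conclusion and Open Problems

For one-bit inputs and constant parameters, the accuracy achievable without io-OT is exactly that of randomized response. It remains open whether beating it implies OT for all large security parameters.

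We also do not know whether counting with error $n^{0.49}$ implies OT when $n$ is polynomial in $\kappa$, or whether Theorem 6.4 holds for polynomially many rounds.

## References

- [BNO08] A. Beimel, K. Nissim, E. Omri. Distributed private data analysis: Simultaneously solving how and what. CRYPTO 2008.
- [CK88] C. Crépeau, J. Kilian. Achieving oblivious transfer using weakened security assumptions. FOCS 1988.
- [CSS12] T.-H. H. Chan, E. Shi, D. Song. Optimal lower bound for differentially private multi-party aggregation. ESA 2012.
- [DKMMN06] C. Dwork, K. Kenthapadi, F. McSherry, I. Mironov, M. Naor. Our data, ourselves: Privacy via distributed noise generation. EUROCRYPT 2006.
- [DMNS06] C. Dwork, F. McSherry, K. Nissim, A. Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.
- [Fur77] H. Furstenberg. Ergodic behavior of diagonal measures and a theorem of Szemerédi on arithmetic progressions. J. Analyse Math., 1977.
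- [GKMPS16] V. Goyal, D. Khurana, I. Mironov, O. Pandey, A. Sahai. Do distributed differentially-private protocols require oblivious transfer? ICALP 2016.
- [GMPS13] V. Goyal, I. Mironov, O. Pandey, A. Sahai. Accuracy-privacy tradeoffs for two-party differentially private protocols. CRYPTO 2013.
- [GMW87] O. Goldreich, S. Micali, A. Wigderson. How to play any mental game. STOC 1987.
- [GX17] S. Goryczka, L. Xiong. A comprehensive comparison of multiparty secure additions with differential privacy. IEEE TDSC, 2017.
- [HMSS19] I. Haitner, N. Mazor, R. Shaltiel, J. Silbak. Channels of small log-ratio leakage and characterization of two-party differentially private computation. TCC 2019.
- [HMST22] I. Haitner, N. Mazor, J. Silbak, E. Tsfadia. On the complexity of two-party differential privacy. STOC 2022.
- [HMSTY25] I. Haitner, N. Mazor, J. Silbak, E. Tsfadia, C. Yan. Computationally differentially private inner-product protocols imply oblivious transfer. CRYPTO 2025.
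- [HNOSS18] I. Haitner, K. Nissim, E. Omri, R. Shaltiel, J. Silbak. Computational two-party correlation: A dichotomy for key-agreement protocols. FOCS 2018.
- [JP14] D. Jetchev, K. Pietrzak. How to fake auxiliary input. TCC 2014.
- [Kil00] J. Kilian. More general completeness theorems for secure two-party computation. STOC 2000.
- [KOV15] P. Kairouz, S. Oh, P. Viswanath. Secure multi-party differential privacy. NIPS 2015.
- [LOZ12] Y. Lindell, E. Omri, H. Zarosim. Completeness for symmetric two-party functionalities – revisited. ASIACRYPT 2012.
- [Mau93] U. Maurer. Secret key agreement by public discussion from common information. IEEE Trans. Inf. Theory, 1993.
- [MMPRTV10] A. McGregor, I. Mironov, T. Pitassi, O. Reingold, K. Talwar, S. Vadhan. The limits of two-party differential privacy. FOCS 2010.
- [MPRV09] I. Mironov, O. Pandey, O. Reingold, S. Vadhan. Computational differential privacy. CRYPTO 2009.
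- [TTV09] L. Trevisan, M. Tulsiani, S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
- [Vad17] S. Vadhan. The complexity of differential privacy. In *Tutorials on the Foundations of Cryptography*, Springer, 2017.
- [War65] S. L. Warner. Randomized response: A survey technique for eliminating evasive answer bias. JASA, 1965.
- [Wul07] J. Wullschleger. Oblivious-transfer amplification. EUROCRYPT 2007. Full treatment in Chapter 7 of the thesis of the same title, arXiv:cs/0608076.

## A Missing Proofs

**Proving Fact 3.1.** Let $U=\mathrm E[S\mid V]$ and $u=\mathrm E[U]$, so that $|u|\le\lambda\le\frac12$. By Bayes' rule, $D_s$ has density $(1+sU)/(1+su)$ with respect to $D$. Relative entropy, in nats, is at most the $\chi^2$-divergence. Hence
$$\mathrm{KL}(D_s\,\|\,D)\le\mathrm E\Big[\Big(\frac{1+sU}{1+su}-1\Big)^2\Big]=\frac{\mathrm{Var}(U)}{(1+su)^2}\le4\lambda^2 .$$
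Relative entropy is additive over products, so for the two product distributions it is at most $4m\lambda^2$. Pinsker's inequality then bounds their statistical distance by $\lambda\sqrt{2m}$. ∎
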